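\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathcal C}
\newcommand{\cw}{\mathcal W}
\newcommand{\cm}{\mathcal M}
\newcommand{\HH}{\mathbb H}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\kz}{\mathrm{KZ}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{A Kohno--Drinfeld theorem for twisted conformal blocks}
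\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a finite group $\Gamma$ act on a simple Lie algebra $\g$. The conformal blocks attached to $\Gamma$-covers of curves carry a projectively flat connection, whose simplest instance comes from the cyclotomic Knizhnik--Zamolodchikov system. We determine its monodromy for every $\g$, every $\Gamma$ and every positive integer level, in every genus and with moving branch points. The answer is a representation of a mapping class group built from the $R$-matrix and the diagram automorphisms of the quantum group at a root of unity.
\end{abstract}
\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

The Knizhnik--Zamolodchikov (KZ) connection describes how the conformal blocks of a simple Lie algebra $\g$ vary when points move on the sphere. By the theorem of Kohno and Drinfeld \cite{Ko,Dr}, its monodromy is given by the $R$-matrix of the quantum group of $\g$. At a positive integer level, the corresponding statement is the equivalence of Kazhdan--Lusztig and Finkelberg \cite{KL,Fi} between integrable modules and the fusion category of a quantum group at a root of unity. For the passage to higher genus, see \cite{BK,AU}.

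An automorphism $\sigma$ of $\g$ of order $N$ gives rise to the cyclotomic KZ connection \cite{En}. For a formal parameter, Brochier \cite{Br} expressed its monodromy through $R$-matrices when $\g^\sigma$ is a Cartan subalgebra, and De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY} treated involutions. The cyclotomic connection belongs to the cover $z\mapsto z^N$, which has two fixed branch points. The same construction exists for any finite group $\Gamma$ acting on $\g$ and any $\Gamma$-cover of a curve \cite{FS,HK}. At a positive integer level $k$ it produces a vector bundle of \emph{twisted conformal blocks} on a Hurwitz space, with a projectively flat connection. Its monodromy is an ``analytic'' projective representation of the mapping class group of the cover. This group contains elements that have no counterpart in the cyclotomic case, such as those that braid the branch points.

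When $\Gamma$ preserves a Borel subalgebra, Deshpande and Mukhopadhyay \cite{DM} showed that these bundles form a crossed modular functor, and computed their ranks. On the side of quantum groups, Keller and M\"uller \cite{KM} twisted the algebras of \cite{AS,BBJ} by diagram automorphisms. As far as we know, the two theories have not been compared.

We attach to a $\Gamma$-cover a finite dimensional skein algebra $A$, made from the quantum group and twisted by the outer part of the cover. The mapping class group acts on $A$, and the inner part of the cover enters this action through a cocycle. We show that $A$ is a product of matrix algebras. Each factor then provides an ``algebraic'' projective representation. Our main result is the following.

\begin{thm}
For every $\g$, $\Gamma$ and $k$, every pointed $\Gamma$-cover, and every choice of irreducible integrable twisted modules at the marked points, the analytic and the algebraic representations are equivalent.
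\end{thm}

The precise statement is Theorem~\ref{thm:main}. No Borel subalgebra needs to be preserved. For example, the theorem covers the action of $(\Z/N)^2$ on $\mathfrak{sl}_N$ that leads to Belavin's elliptic $r$-matrix \cite{KT}. As an application, we show that the twisted monodromy is asymptotically faithful. The theorem concerns positive integer levels, so it does not contain the formal results of \cite{Br,DNTY}.

We take as known the untwisted equivalence and the results of \cite{HK,DM}. The proof then has three steps.
\begin{enumerate}
\item We show that the Kazhdan--Lusztig--Finkelberg equivalence is equivariant for diagram automorphisms (Section~\ref{sec:rigid}). This follows from a rigidity property of the fusion category and does not depend on how the equivalence is constructed.
\item When $\Gamma$ acts by diagram automorphisms, we let $A$ act on conformal blocks by creating, moving and fusing untwisted points. We prove that this identifies $A$ with the product of their endomorphism algebras (Section~\ref{sec:action}). The models for this step are the untwisted results of \cite{Ro,AS} and the comparison of homotopy field theories in \cite{TV}.
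\item For general $\Gamma$, we remove the inner part by a gauge transformation. The ambiguity in this transformation produces the cocycle (Section~\ref{sec:equiv}).
\end{enumerate}

\subsection{Notation}
Let $G$ be the simply connected group of $\g$ and $Z$ its centre. Fix a pinning and let $O$ be the group of diagram automorphisms, so that $\Aut(\g)=(G/Z)\rtimes O$. Long roots have square length $2$. Let $\Lambda$ be the weight lattice, $\omega_i$ the fundamental weights in Bourbaki's numbering, $\rho$ their sum and $\theta$ the highest root. Fix an integer $k\geq1$ and put
\[
\kappa=k+h^\vee,\qquad \Lambda_k=\{\lambda\text{ dominant}:(\lambda,\theta)\leq k\},\qquad h_\lambda=\frac{(\lambda,\lambda+2\rho)}{2\kappa}.
\]

Let $q=e^{\pi i/l\kappa}$, where $l$ is the lacing number. Let $\cc$ be the category of tilting $U_q(\g)$-modules modulo negligible morphisms. It is a modular category, with simple objects $V_\lambda$, $\lambda\in\Lambda_k$, and twists $e^{2\pi ih_\lambda}$ \cite{BK}. The group $O$ acts on $U_q(\g)$ and preserves the $R$-matrix, so it acts on $\cc$ by ribbon functors $T_d$. The \emph{pinned} isomorphism $\psi_{d,\lambda}:T_dV_\lambda\to V_{d\lambda}$ is the one that matches the highest weight vectors.

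Let $\Gamma$ be a finite group with a homomorphism to $\Aut(\g)$. A \emph{$\Gamma$-surface} consists of a compact connected oriented surface $\Sigma$ with $r\geq1$ boundary circles, a principal $\Gamma$-bundle $Q$ on $\Sigma$, and a marked point of $Q$ over each circle. We denote by $\sigma_1,\dots,\sigma_r\in\Gamma$ the boundary monodromies and by $d_1,\dots,d_r$ their images in $O$. We put $P=Q\times_\Gamma O$ and $Z_P=P\times_OZ$.

Let $\tilde\Gamma=\Gamma\times_{\Aut(\g)}(G\rtimes O)$, an extension of $\Gamma$ by $Z$. Since $\pi_1(\Sigma)$ is free, $Q$ lifts to a $\tilde\Gamma$-bundle $\tilde Q$. We fix one lift. The others are the $\tilde Q\ot z$, for $z\in H^1(\Sigma;Z_P)$.

\section{Statement of the results}

\subsection{Algebraic representations}
Consider the local system of ribbon categories $\cc_P=P\times_O\cc$ on $\Sigma$.

\begin{defi}
The twisted skein algebra $A=A(\Sigma,P)$ is spanned by the isotopy classes of closed ribbon graphs in $\Sigma\times[0,1]$ whose edges and coupons are coloured by locally constant objects and morphisms of $\cc_P$. The relations are those that hold in $\cc$ inside a ball. The product is given by stacking.
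\end{defi}

Thus a strand that goes around a loop of monodromy $d$ changes its colour by $T_d$. To describe $A$ concretely, present $\Sigma$ as a disc with $m$ bands, of monodromies $e_1,\dots,e_m\in O$. Push all crossings and coupons into the disc, and decompose the strands in each band into simple objects. This gives a surjection
\begin{equation}\label{eq:span}
\bigoplus_{\lambda_1,\dots,\lambda_m\in\Lambda_k}\Hom_\cc\Bigl(\one,\bigotimes_{j=1}^m V_{\lambda_j}\ot T_{e_j}V_{\lambda_j}^*\Bigr)\longrightarrow A.
\end{equation}
In these coordinates, the product and the action of diffeomorphisms are computed with $R$-matrices and Clebsch--Gordan maps. The left side is the space of invariants in the twisted algebra of \cite{KM}, formed for $\cc$.

For $\lambda\in\Lambda_k$ fixed by $d_i$, let $\ell_{i,\lambda}$ be the loop parallel to the $i$th boundary circle, coloured by $V_\lambda$ at the marked point and closed by the pinned isomorphism. It is central in $A$. For a tuple $\chi$ of functions $\chi_i:\Lambda_k^{d_i}\to\C$, put
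\[
A_\chi=A/(\ell_{i,\lambda}-\chi_i(\lambda)).
\]

\begin{thm}\label{thm:alg}
The map \eqref{eq:span} is bijective. Each $A_\chi$ is either zero or a full matrix algebra, and $A=\prod_\chi A_\chi$.
\end{thm}

The centre $Z$ acts on $V_\lambda$ through the character $\lambda$. A graph $a$ with simple colours therefore has a class $[a]\in H_1(\Sigma;\Hom(Z_P,\C^\times))$. Here a strand directed upwards stands for the object that colours it. The formula $z\cdot a=\langle z,[a]\rangle a$ defines an action of $H^1(\Sigma;Z_P)$ on the algebra $A$.

Let $\cm$ be the group of isotopy classes of orientation preserving automorphisms of $(\Sigma,Q)$ that permute the marked points. For $\phi\in\cm$, define $z_\phi$ by $\phi_*\tilde Q\cong\tilde Q\ot z_\phi$. This is a cocycle, so that
\begin{equation}\label{eq:star}
\phi\star a=z_\phi\cdot\phi(a)
\end{equation}
is an action of $\cm$ on $A$. Suppose that $\phi$ preserves a non-zero factor $A_\chi$. By the Skolem--Noether theorem, the linear equations
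\begin{equation}\label{eq:linear}
\rho_\alg(\phi)\,a=(\phi\star a)\,\rho_\alg(\phi),\qquad a\in A_\chi,
\end{equation}
have an invertible solution in $A_\chi$, unique up to a scalar. This defines a projective representation $\rho_\alg$ of the stabilizer of $A_\chi$ in the simple $A_\chi$-module.

\begin{rmk}
Let $(a_j)$ and $(a^j)$ be dual bases of $A_\chi$ for the trace form. Then $\rho_\alg(\phi)$ is proportional to $\sum_j(\phi\star a_j)\,x\,a^j$, for any $x\in A_\chi$ that makes this sum non-zero. If the action of $\Gamma$ lifts to $G\rtimes O$, one can choose $\tilde Q$ so that all the $z_\phi$ are trivial.
\end{rmk}

\subsection{Twisted conformal blocks, analytic representations}
Give the interior of $\Sigma$ the structure of a punctured curve $C^\circ=C\setminus\{p_1,\dots,p_r\}$. The bundle of Lie algebras $\g_Q=Q\times_\Gamma\g$ on $C^\circ$ has a flat connection $\nabla^Q$. Its sections over the punctured formal disc at $p_i$ have a central extension, with cocycle $\operatorname{Res}(\nabla^QX,Y)$. This is the affine Lie algebra twisted by $\sigma_i$. Let $W_i$ be an irreducible integrable highest weight module of level $k$ over it. We work with the coinvariants
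\[
\HH(\Sigma,Q;W)=(W_1\ot\dots\ot W_r)_{\g_Q(C^\circ)},
\]
and call them twisted conformal blocks.

For any $\Gamma$, these spaces form a vector bundle of finite rank on the Hurwitz stack, and the Sugawara construction gives it a flat projective connection \cite[Theorem C]{HK}. We include tangent vectors at the marked points among the moduli. The monodromy is then a projective representation $\rho_\kz$ of the subgroup $\cm_W\subset\cm$ that preserves the labels $W_i$.

The lift of $\sigma_i$ to $G\rtimes O$ given by $\tilde Q$ is conjugate under $G$ to $\eta(e^{2\pi i/N})d_i$, for some $N$ and some $d_i$-invariant cocharacter $\eta$ of the maximal torus. Let $t$ be a coordinate at $p_i$. Conjugation by $\eta(t^{1/N})$ identifies the affine algebra twisted by $\sigma_i$ with the one twisted by $d_i$ \cite[Theorem 8.5]{Ka}. Let $\bar W_i$ be the module over the latter that corresponds to $W_i$.

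To an irreducible integrable module $U$ twisted by $d\in O$, we attach the function
\[
\chi_U(\lambda)=S^d_{U,\lambda}/S^d_{U,0},\qquad\lambda\in\Lambda_k^d.
\]
Here $S^d$ is the crossed $S$-matrix, normalized as in \eqref{eq:chi} below. Explicit formulas for it, of Kac--Peterson type, are given in \cite{DM}. Put $\chi(W)=(\chi_{\bar W_1},\dots,\chi_{\bar W_r})$.

\subsection{Equivalence of representations}

\begin{thm}\label{thm:main}
The group $\cm_W$ preserves $A_{\chi(W)}$. There is an algebra isomorphism $\pi:A_{\chi(W)}\to\End\HH(\Sigma,Q;W)$ such that
\[
\rho_\kz(\phi)\,\pi(a)\,\rho_\kz(\phi)^{-1}=\pi(\phi\star a),\qquad\phi\in\cm_W.
\]
In particular, $\rho_\kz$ and $\rho_\alg$ are equivalent. Every non-zero factor of $A$ arises in this way from exactly one $W$.
\end{thm}

Part (b) of the next statement is a twisted analogue of the asymptotic faithfulness theorems of \cite{An,FWW}.

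\begin{cor}\label{cor:main}
Let $\cm^0\subset\cm$ be the subgroup that fixes each marked point.
\begin{enumerate}[(a)]
\item The representation of $\cm^0$ in $\prod_W\End\HH(\Sigma,Q;W)$ is defined over a cyclotomic field.
\item Suppose that $\phi\in\cm^0$ changes the isotopy class of some simple closed curve of $\Sigma$. Then for every large enough $k$ there is a $W$ for which $\rho_\kz(\phi)$ is not a scalar.
\end{enumerate}
\end{cor}

\section{Crossed modular categories}

In this section $\Gamma=O$. We state the two known results on which we rely, and draw one consequence. Let $\cw_d$ be the category of finite sums of irreducible integrable modules of level $k$ twisted by $d\in O$. The objects of $\cw_1$ are called \emph{neutral}, and the simple ones are denoted by $L_\lambda$. Untwisted conformal blocks make $\cw_1$ a modular category \cite{BK}.

\begin{thm}[\cite{KL,Lu,Fi}]\label{thm:KLF}
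There is a ribbon equivalence $\Phi:\cw_1\to\cc$ such that $\Phi(L_\lambda)\cong V_\lambda$.
\end{thm}

See also \cite{Dir}. The pairs $(\g,k)=(E_6,1)$, $(E_7,1)$, $(E_8,1)$, $(E_8,2)$ are left out in \cite{Fi}. For these, both categories are pointed or of Ising type, and are therefore determined by their fusion rules, twists and dimensions \cite{DGNO}.

\begin{thm}[\cite{HK,DM}]\label{thm:DM}
The sum $\cw=\bigoplus_d\cw_d$ is an $O$-crossed ribbon fusion category with neutral component $\cw_1$. The action $d\mapsto T'_d$ is given by twisting modules. The spaces $\HH$, with their connections, form a crossed modular functor. In particular:
\begin{enumerate}[(a)]
\item $\HH$ is a linear functor of each label. Changing a marked point by $d$ amounts to acting by $d$ on its label. A circle labelled by $\one$ may be filled in.
\item Let $\Sigma_\gamma$ be obtained by cutting $\Sigma$ along a curve $\gamma$ of monodromy $d$. Sewing gives an isomorphism
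\[
\HH(\Sigma;W)\cong\bigoplus_{U\in\operatorname{Irr}\cw_d}\HH(\Sigma_\gamma;W,U,U^*).
\]
These isomorphisms are natural and associative. Disjoint unions go to tensor products.
\item In genus zero, for a suitable choice of marked points, $\HH(\Sigma;W)=\Hom(\one,W_1\ot\dots\ot W_r)$. Parallel transport is given by the braiding and the twist of $\cw$, and sewing by composition.
\end{enumerate}
\end{thm}

The projective ambiguity comes from the Hodge bundle of the closed curve. It is absent when that curve is fixed and only neutral points move.

For $U\in\cw_d$, the crossed braiding has the form $c_{U,X}:U\ot X\to T'_dX\ot U$. A neutral point $X$ that goes around $U$ acts by
\[
M_{U,X}=c_{T'_dX,U}\,c_{U,X}:U\ot X\longrightarrow U\ot T'_dX.
\]
Let $\psi'_{d,\lambda}:T'_dL_\lambda\to L_{d\lambda}$ be the isomorphism that matches the highest weight vectors. For $U$ simple and $d\lambda=\lambda$, our normalization of the crossed $S$-matrix is
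\begin{equation}\label{eq:chi}
(\id_U\ot\tr_{L_\lambda})\bigl((\id_U\ot\psi'_{d,\lambda})M_{U,L_\lambda}\bigr)=\chi_U(\lambda)\id_U.
\end{equation}
The loops $\ell_{i,\lambda}$ are oriented so as to match this formula.

The following lemma is a crossed form of a familiar consequence of modularity; compare \cite{Mu}.

\begin{lem}\label{lem:annulus}
Let $W\in\cw_d$ be simple, let $X,Y$ be neutral, and let $f:W\ot X\to W\ot Y$. There is a finite sum
\[
\sum_j(\id_U\ot u_j)\,(M_{U,X_j}\ot\id_{R_j})\,(\id_U\ot v_j),
\]
where the objects $X_j,R_j$ and the morphisms $u_j,v_j$ lie in $\cw_1$ and do not depend on $U$, which equals $f$ for $U=W$ and vanishes for every other simple $U\in\cw_d$.
\end{lem}

\begin{proof}
The object $N=U\ot W^*$ is neutral. Since $\cw_1$ is modular,
\[
p=(\dim\cw_1)^{-1}\sum_{\lambda\in\Lambda_k}\dim L_\lambda\;(\id_N\ot\tr_{L_\lambda})(c_{L_\lambda,N}\,c_{N,L_\lambda})
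\]
is the projection of $N$ onto its isotypic component of type $\one$. It is zero if $U\not\cong W$, and it is $(\dim W)^{-1}\mathrm{coev}\circ\mathrm{ev}$ if $U=W$. Accordingly, the composite
\[
U\ot X\xrightarrow{\mathrm{coev}}U\ot W^*\ot W\ot X\xrightarrow{p\ot f}U\ot W^*\ot W\ot Y\xrightarrow{\mathrm{ev}}U\ot Y
\]
is $0$ or $f/\dim W$. For $L=L_\lambda$ and $L'=T'_{d^{-1}}L$, the hexagon axioms give
\[
c_{L,N}\,c_{N,L}=(\id_U\ot c_{L,W^*})(M_{U,L'}\ot\id_{W^*})(\id_U\ot c_{W^*,L}).
\]
So each term of the composite has the required form, with $X_j=L'$ and with the neutral object $R_j=W^*\ot L^*\ot W\ot X$.
\end{proof}

\section{Diagram automorphisms of the fusion category}\label{sec:rigid}

We now compare the actions $T$ and $T'$. There is nothing to prove if $O$ is trivial. We therefore assume that $\g$ has type $A$, $D$ or $E_6$, so that $q=e^{\pi i/\kappa}$.

\subsection{Rigidity}
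In type $A$ the next proposition is known \cite{EM}. The use of Cartan components in its proof is inspired by \cite{NT}, and the use of paths and double braidings by \cite{We}.

\begin{prop}\label{prop:soft}
A braided autoequivalence $F$ of $\cc$ that fixes the isomorphism classes of simple objects is monoidally isomorphic to the identity.
\end{prop}

\begin{proof}
Choose isomorphisms $F(V_\lambda)\cong V_\lambda$, taking the canonical one for $\lambda=0$. Then $F$ acts on the morphisms between tensor products of simple objects. This action respects compositions and tensor products, and fixes the braidings. We have to rescale the isomorphisms so that it becomes trivial.

\emph{Step 1: Cartan components.} For $\lambda=\sum n_i\omega_i$, the space $\Hom(V_\lambda,\bigotimes V_{\omega_i}^{\ot n_i})$ is a line. As $F$ is braided, its eigenvalue on this line does not depend on the order of the factors. Rescale so that this eigenvalue is $1$. Then $F$ fixes every embedding $V_{\lambda+\lambda'}\to V_\lambda\ot V_{\lambda'}$ with $\lambda+\lambda'\in\Lambda_k$, and also the corresponding projection.

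\emph{Step 2: edges.} The module $V=V_{\omega_1}$ is minuscule. An \emph{edge} is a pair $(\lambda,\mu)$, where $\mu$ is a weight of $V$ and $\lambda,\lambda+\mu\in\Lambda_k$. Let $f(\lambda,\mu)$ be the eigenvalue of $F$ on the line $\Hom(V_{\lambda+\mu},V_\lambda\ot V)$. Suppose that $(\lambda+\omega_i,\mu)$ is also an edge, and consider the map of $U_q(\g)$-modules
\[
V_{\lambda+\omega_i+\mu}\to V_{\omega_i}\ot V_{\lambda+\mu}\to V_{\omega_i}\ot V_\lambda\ot V\to V_{\lambda+\omega_i}\ot V.
\]
Since $V_\lambda$ is simple, the singular vector of weight $\lambda+\mu$ in $V_\lambda\ot V$ has a non-zero component $v_\lambda\ot v_\mu$, where $v_\lambda$ is the highest weight vector. The composite thus produces a non-zero component $v_{\lambda+\omega_i}\ot v_\mu$. Its target is semisimple, because its highest weights lie in the closed alcove. Hence the composite is non-zero in $\cc$, and Step~1 gives $f(\lambda+\omega_i,\mu)=f(\lambda,\mu)$.

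Every edge of direction $\mu$ is obtained from the smallest one by adding fundamental weights. So $f(\lambda,\mu)=f(\mu)$ depends only on $\mu$. We say that $\mu$ \emph{occurs} if it is the direction of some edge.

Next, take non-zero maps $V_\lambda\to V_{\lambda+\mu}\ot V^*$ and $V_{\lambda+\mu}\to V_\lambda\ot V$, compose them, and apply the evaluation $V\ot V^*\to\one$. The result is non-zero, by duality and multiplicity one. Therefore
\begin{equation}\label{eq:dual}
F\text{ acts on }\Hom(V_\lambda,V_{\lambda+\mu}\ot V^*)\text{ by }t/f(\mu),
\end{equation}
for a constant $t$.

\emph{Step 3: the function $f$ is a character.} We claim that there is a character $\xi$ of $\Lambda\oplus\Z$ such that $f(\mu)=\xi(\mu,1)$ whenever $\mu$ occurs. In type $A$, the vectors $(\mu,1)$ are linearly independent. In type $D$, the weights of $V$ are the $\pm\varepsilon_i$, and \eqref{eq:dual} gives $f(\varepsilon_i)f(-\varepsilon_i)=t$. The claim follows in both cases, since $\C^\times$ is divisible. Type $E_6$ is treated in Lemma~\ref{lem:E6} below.

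\emph{Step 4: conclusion.} Rescaling by means of $\lambda\mapsto\xi(\lambda,0)$ makes $f$ constant. The constant is $f(0,\omega_1)=1$. Paths of edges give a basis of $\Hom(V_\nu,V_\lambda\ot V^{\ot n})$. So $F$ acts trivially on $\Hom(V_\nu,V_\lambda\ot X)$ for every simple summand $X$ of a power of $V$. In types $A$ and $E_6$ every simple object is such a summand, and the proof is complete.

In type $D$ these summands are the non-spinorial objects. Using the braiding, we are left with the spaces $\Hom(V_\nu,V_\lambda\ot V_\mu)$ for spinorial $\lambda,\mu$. An element of this space is obtained from the coevaluation $\one\to V_\lambda\ot V_{\lambda^*}$ and a morphism $V_{\lambda^*}\ot V_\nu\to V_\mu$, and $F$ fixes the latter. So $F$ acts by a scalar that depends only on $\lambda$. By the braiding, it also depends only on $\mu$, so it is a constant. We remove it by rescaling all the spinorial objects by a suitable square root.
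\end{proof}

\begin{lem}\label{lem:E6}
The claim of Step~3 holds in type $E_6$.
\end{lem}

\begin{proof}
Let $\mu,\nu,\tau$ be weights of $V$ with sum zero, and suppose that $\lambda$, $\lambda+\mu$ and $\lambda+\mu+\nu$ lie in $\Lambda_k$. Put $n=(\lambda+\rho,\mu-\nu)$. We first show that, for a constant $t_0$,
\begin{equation}\label{eq:triangle}
n\not\equiv0,-2\pmod\kappa\quad\Longrightarrow\quad f(\mu)f(\nu)f(\tau)=t_0.
\end{equation}

We have $V\ot V=V_{2\omega_1}\oplus V_{\omega_3}\oplus V^*$, where terms outside $\Lambda_k$ are omitted. The operator $s=q^{-1/3}c_{V,V}$ acts on the first two summands by $q$ and $-q^{-1}$. Let $E=\Hom(V_{\lambda+\mu+\nu},V_\lambda\ot V\ot V)$. The summand $V^*$ contributes a line to $E$. By \eqref{eq:dual}, $F$ acts on this line by $t_0/f(\tau)$, for a constant $t_0$.

The space $E$ has a basis indexed by the paths $p'=(\mu',\nu')$ with $\mu'+\nu'=\mu+\nu$ and $\lambda+\mu'\in\Lambda_k$. Let $X_1$ be the double braiding of the first two factors, multiplied by $q^{2(\omega_1,\rho)}$, and let $X_2=sX_1s$. Both are diagonal in this basis. Since $(\mu',\nu')=-2/3$, their eigenvalues are
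\[
x_{p'}=q^{2(\lambda+\rho,\mu')},\qquad y_{p'}=q^{2(\lambda+\rho,\nu')-2}.
\]

Suppose that $f(\mu)f(\nu)\neq t_0/f(\tau)$. The eigenspace of $F$ that contains $p=(\mu,\nu)$ is stable under $s$ and $X_1$, and has no component along $V^*$. On it we have $s-s^{-1}=q-q^{-1}$, and hence $sX_2-X_1s=(q-q^{-1})X_2$. So a path $p'\neq p$ can appear in $sp$ only if $x_{p'}=y_p$, that is, if
\[
(\lambda+\rho,\mu'-\nu)\equiv-1\pmod\kappa.
\]
This fails for $\mu'=\nu$. For $\mu'\neq\mu,\nu$, the products $(\mu',\mu)$ and $(\mu',\nu)$ are at most $1/3$ and have sum $2/3$. Then $\beta=\mu'-\nu$ is a root with $(\mu',\beta)=1$. The congruence would give $(\lambda+\mu'+\rho,\beta)\equiv0$, which is impossible for $\lambda+\mu'\in\Lambda_k$. Thus $p$ is an eigenvector of $s$, and $y_p=q^{\pm2}x_p$. This means $n\equiv0$ or $-2$, which proves \eqref{eq:triangle}.

We now exhibit enough triangles. Denote the affine fundamental weights by $a_i$, $b_i$ $(i\in\Z/3)$ and $c$. They have levels $1$, $2$ and $3$, with $a_0$ at the affine node and $a_1$ at the node of $\omega_1$. The simple roots are
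\[
\alpha_{a_i}=2a_i-b_i,\qquad\alpha_{b_i}=2b_i-a_i-c,\qquad\alpha_c=2c-b_0-b_1-b_2.
\]
The $27$ weights of $V$, written at level zero, are listed below. Those in the $j$th line occur exactly when $k\geq j$.
\[
\begin{array}{lll}
\mathsf A_i=a_{i+1}-a_i,\\
\mathsf B_i=b_{i+1}-a_i-a_{i+1},&\mathsf B'_i=a_i+a_{i+1}-b_i,&\mathsf C_i=b_i-b_{i+1},\\
\mathsf D_i=c-b_{i+1}-a_i,&\mathsf D'_i=b_i+a_{i+1}-c,&\mathsf E_i=-\mathsf A_i-\mathsf C_i,\\
\mathsf F_i=b_i+b_{i+1}-c-a_{i+1},&\mathsf F'_i=c+a_i-b_i-b_{i+1}.
\end{array}
\]
In the following table, a row is used only if $\lambda$ has level at most $k$. The weight $\lambda$ is then brought to level $k$ by adding a multiple of $a_0$.
\[
\begin{array}{c|c|c|c}
(\mu,\nu,\tau)&\lambda&\mu-\nu&n\\\hline
(\mathsf A_0,\mathsf A_1,\mathsf A_2)&a_0&2\alpha_{a_1}+2\alpha_{b_1}+2\alpha_c+\alpha_{b_0}+\alpha_{b_2}&8\\
(\mathsf B_0,\mathsf B'_1,\mathsf A_2)&a_0+a_1&2\alpha_{b_1}+2\alpha_c+\alpha_{b_0}+\alpha_{b_2}&6\\
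(\mathsf B'_1,\mathsf B_1,\mathsf C_1)&b_1&\alpha_{a_1}+\alpha_{a_2}&2\\
(\mathsf D_0,\mathsf D'_1,\mathsf A_2)&a_0+b_1&2\alpha_c+\alpha_{b_0}+\alpha_{b_2}&4\\
(\mathsf D_1,\mathsf D'_0,\mathsf C_2)&a_1+b_2&\alpha_c-\alpha_{a_1}&-1\\
(\mathsf D_1,\mathsf D'_1,\mathsf E_1)&a_1+b_2&-\alpha_{a_1}-\alpha_{b_1}-\alpha_{a_2}-\alpha_{b_2}&-6\\
(\mathsf F_1,\mathsf B'_1,\mathsf D_1)&a_2+c&\alpha_{b_1}-\alpha_{a_2}&-1\\
(\mathsf F'_1,\mathsf D'_1,\mathsf B_1)&b_1+b_2&-\alpha_{b_1}-\alpha_{b_2}-\alpha_{a_2}&-5
\end{array}
\]
Since $\kappa\geq13$, \eqref{eq:triangle} applies to each row. It also applies to the rows obtained by the rotation $i\mapsto i+1$ of the affine diagram, which preserves $n$ modulo $\kappa$.

The vectors $(\mu,1)$ for $\mu=\mathsf A_i,\mathsf B_i,\mathsf D_0$ are linearly independent. Choose $\xi$ to agree with $f$ on those that occur. The first row gives $\xi(0,3)=t_0$. So if $\xi$ agrees with $f$ on two weights of a row, it agrees on the third. The second and third rows give agreement on the $\mathsf B'_i$ and the $\mathsf C_i$. The next two give it successively on $\mathsf D'_1,\mathsf D_2,\mathsf D'_0,\mathsf D_1,\mathsf D'_2$. The last three give it on the $\mathsf E_i$, $\mathsf F_i$ and $\mathsf F'_i$. In each case, the row is available as soon as the weight in question occurs.
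\end{proof}

\subsection{Equivariance}

\begin{thm}\label{thm:equivariant}
The equivalence $\Phi$ can be made $O$-equivariant, in such a way that it takes $\psi'_{d,\lambda}$ to $\psi_{d,\lambda}$ whenever $d\lambda=\lambda$.
\end{thm}

\begin{proof}
Identify $\cw_1$ with $\cc$ by $\Phi$. By Proposition~\ref{prop:soft}, there are monoidal isomorphisms $\eta_d:T'_d\to T_d$. Define scalars
\[
e_d(\lambda)=\psi_{d,\lambda}\,\eta_d\,(\psi'_{d,\lambda})^{-1}.
\]
We need the $\eta_d$ to be compatible with products in $O$, and $e_d(\lambda)$ to be $1$ when $d\lambda=\lambda$.

Let $d$ be an involution, and write $e=e_d$. Let $\lambda,\mu,\nu\in\Lambda_k$ be such that $\nu-\lambda$ is an extremal weight of $V_\mu$. Then $\Hom(V_\nu,V_\lambda\ot V_\mu)$ is a line, both for $\g$ and in $\cc$. Assume that $d$ fixes $\nu$, and that it either fixes both $\lambda$ and $\mu$ or exchanges them. We claim that
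\begin{equation}\label{eq:e}
e(\nu)=e(\lambda)e(\mu).
\end{equation}

To see this, let $d$ act on the line by means of the pinned isomorphisms. In the second case, follow this action by the braiding, divided by $e^{\pi i(h_\nu-h_\lambda-h_\mu)}$. The resulting operator has square $1$, so it is a sign. For $T'$ it is the sign obtained for $\g$-modules. Indeed, three-point blocks are $O$-equivariant quotients of spaces of $\g$-coinvariants, and the normalized braiding is the flip. For $T$, let the parameter run through $e^{\pi iu}$, $0\leq u\leq1/\kappa$. Along this arc the three Weyl modules are simple, hence tilting, so their space of intertwiners remains a line. The sign varies continuously, and is again the one obtained for $\g$-modules. Since $\eta_d$ is monoidal, the ratio of the two signs is $e(\lambda)e(\mu)/e(\nu)$. This proves \eqref{eq:e}.

In types $A$, $D_{2n+1}$ and $E_6$, we have $O=\{1,d\}$ and $d\lambda=\lambda^*$. Taking $\nu=0$ in \eqref{eq:e} gives $e(\lambda)e(d\lambda)=1$, which is the compatibility with $d^2=1$.

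In type $D_{2n}$, the two half-spin modules are self-dual and generate $\cc$. So the group of monoidal automorphisms of the identity is $Z\cong(\Z/2)^2$, and the obstruction to compatibility lies in $H^2(O,Z)$. This group vanishes, because $Z$ is a free $\mathbb F_2[S]$-module for a Sylow $2$-subgroup $S$ of $O$. We choose the $\eta_d$ to be compatible. Then again $e(\lambda)e(d\lambda)=1$ for every involution $d$.

By \eqref{eq:e}, $e$ is multiplicative on the fixed weights of $\Lambda_k$, and it equals $1$ on the weights $\omega_i+d\omega_i$. It remains to treat the fixed fundamental weights that lie in $\Lambda_k$.
\begin{itemize}
\item In type $A_{2n-1}$, we arrange that $e(\omega_n)=1$ by multiplying $\eta_d$, if necessary, by a generator of $Z$. This preserves compatibility, since $d$ inverts $Z$.
\item In type $D_{2n+1}$, we arrange that $e(\omega_1)=1$ in the same way. In type $D_{2n}$, this equality follows from \eqref{eq:e}, applied to the two half-spin modules. In both cases \eqref{eq:e} gives $e(\omega_{i+1})=e(\omega_i)e(\omega_1)$ for the other fixed fundamental weights.
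\item In type $E_6$, \eqref{eq:e} gives $e(\omega_2)=e(\omega_1)e(\omega_6)=1$ and $e(\omega_4)=e(\omega_2)^2=1$.
\end{itemize}
Finally, in type $D_4$ a weight $\lambda$ fixed by an element of order $3$ is fixed by all of $O$. Then $d\mapsto e_d(\lambda)$ is a character of $O$ that is trivial on involutions, so it is trivial.
\end{proof}

From now on we identify $\cw_1$ with $\cc$, together with their actions of $O$.

\section{A skein action arising from the connection}\label{sec:action}

In this section $\Gamma=O$ and $Q=P$. Fix simple labels $W=(W_1,\dots,W_r)$.

\subsection{Construction of the action}
We enlarge $A$ to the \emph{skein category} $\mathcal A(\Sigma)$. Its objects are finite sets $x$ of framed points in the interior of $\Sigma$, coloured by $\cc_P$. Its morphisms are skeins with these endpoints, so that $A=\End(\emptyset)$. Let $H_W(x)$ be the space of blocks with the labels $W$ and the additional neutral points $x$.

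\begin{prop}\label{prop:action}
The spaces $H_W(x)$ form a module over $\mathcal A(\Sigma)$. The action is compatible with sewing and with the action of mapping classes. The loop $\ell_{i,\lambda}$ acts by $\chi_{W_i}(\lambda)$.
\end{prop}

\begin{proof}
A path of configurations acts by parallel transport. Suppose that a disc $B$ contains points coloured by $X_1,\dots,X_n$. Sewing along $\partial B$ replaces them by one point coloured by $X_1\ot\dots\ot X_n$, on which the morphisms of $\cc$ act. This defines the action of a coupon. Put a ribbon graph in general position with respect to the height, and regard its local extrema as coupons. The graph then acts by a composite of operators of these two kinds.

Consider a box $B\times[s,t]$ whose boundary meets the graph only at the top and the bottom. By Theorem~\ref{thm:DM}(b,c), the operator depends on the part inside the box only through its evaluation in $\cc$. In particular, the skein relations hold.

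Two general positions of the same graph are related by three kinds of moves: isotopies that preserve the heights up to reparametrization, exchanges of the heights of distant coupons, and changes inside a box. The first kind preserves the operator by flatness and by the naturality of sewing. The second does so because $\HH$ is a functor of each label, and the third has just been treated.

The compatibilities follow from Theorem~\ref{thm:DM}(b). The last assertion follows from \eqref{eq:chi} and Theorem~\ref{thm:equivariant}.
\end{proof}

\subsection{Irreducibility}

\begin{prop}\label{prop:simple}
The $\mathcal A(\Sigma)$-module $H_W$ is non-zero and simple.
\end{prop}

\begin{proof}
Assume first that $\Sigma$ has genus zero, and put $N_j=W_1\ot\dots\ot W_j$. We show by induction on $j$ that every morphism $f:N_j\ot X\to N_j\ot Y$, with $X$ and $Y$ neutral, is given by a skein in a region surrounding the first $j$ holes. For $j=0$ we use a coupon.

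For $j\geq1$, the object $R=N_{j-1}^*\ot N_{j-1}$ is neutral. By duality, $f$ factors as
\begin{multline*}
N_{j-1}\ot W_j\ot X\xrightarrow{\id\ot f'}N_{j-1}\ot W_j\ot R\ot Y\\
\xrightarrow{c_{R,W_j}^{-1}}N_{j-1}\ot R\ot W_j\ot Y\xrightarrow{\mathrm{ev}}N_{j-1}\ot W_j\ot Y.
\end{multline*}
The first arrow is a skein around the $j$th hole, by Lemma~\ref{lem:annulus}. The second moves a neutral point past that hole. The third comes from a morphism $N_{j-1}\ot R\to N_{j-1}$, which is a skein by induction.

Every object of $\mathcal A(\Sigma)$ is isomorphic to a single point $X$, and $H_W(X)=\Hom(\one,N_r\ot X)$. This space is non-zero for the neutral object $X=N_r^*$. By semisimplicity, a non-zero vector of $H_W(X)$ is carried to any given vector of $H_W(Y)$ by some morphism $N_r\ot X\to N_r\ot Y$. This settles genus zero.

We continue by induction on the genus. Let $\gamma$ be a non-separating curve, of monodromy $d$. By Theorem~\ref{thm:DM}(b), the restriction of $H_W$ to $\mathcal A(\Sigma_\gamma)$ is a sum of modules indexed by $U\in\operatorname{Irr}\cw_d$. These are non-zero and simple by induction. By Lemma~\ref{lem:annulus} with $X=Y=\one$, the projection $p_U$ onto each of them is given by a skein near $\gamma$. So a submodule $H'\subset H_W$ restricts to $\bigoplus_{U\in S}p_UH_W$, for some set $S$.

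Let $\gamma_-$ and $\gamma_+$ be parallel copies of $\gamma$, with projections $p_U^\pm$. Isotopies act by morphisms of $\mathcal A(\Sigma)$. Hence, for any $x$ that avoids both curves,
\[
H'(x)=\bigoplus_{U\in S}p_U^-H_W(x)=\bigoplus_{U\in S}p_U^+H_W(x).
\]
It follows that $p_U^-p_{U'}^+H_W(x)=0$ when $U\in S$ and $U'\notin S$. By sewing, this space is the tensor product of a space of blocks for the annulus between $\gamma_-$ and $\gamma_+$ and a space of blocks for its complement. By induction, we can place neutral points in the two pieces so that both factors are non-zero. Therefore $S$ is empty or is all of $\operatorname{Irr}\cw_d$.
\end{proof}

\subsection{The structure of the skein algebra}

\begin{thm}\label{thm:iso}
The action map $A\to\prod_W\End\HH(\Sigma,P;W)$ is an isomorphism, and \eqref{eq:span} is bijective. The tuples $\chi(W)$ are pairwise distinct.
\end{thm}

\begin{proof}
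By \eqref{eq:span}, the skein algebra of the $i$th boundary annulus is spanned by the loops $\ell_{i,\lambda}$. By Lemma~\ref{lem:annulus}, it separates the simple objects of $\cw_{d_i}$. So the $\chi(W)$ are distinct.

By Proposition~\ref{prop:simple}, each $\HH(\Sigma,P;W)=H_W(\emptyset)$ is either zero or a simple $A$-module. The non-zero ones are pairwise non-isomorphic, since their central characters differ. By the density theorem, the action map is surjective.

We now count dimensions. Let $\Sigma'$ be the double of $\Sigma$, with the doubled bundle and one point labelled by $\one$. Cut $\Sigma'$ along the doubles of the $m$ arcs that cross the bands. These curves have trivial monodromy, and their complement is a sphere with $2m$ holes on which the bundle is trivial. By Theorem~\ref{thm:DM}, $\dim\HH(\Sigma')$ is the dimension of the left side of \eqref{eq:span}.

Cutting along $\partial\Sigma$ instead gives
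\[
\dim\HH(\Sigma')=\sum_W\dim\HH(\Sigma;W)\,\dim\HH(\bar\Sigma;W^*),
\]
where $\bar\Sigma$ is the mirror image of $\Sigma$. The two factors in each term are equal. Indeed, by cutting we may assume that the genus is zero. They are then the multiplicities of $\one$ in $W_1\ot\dots\ot W_r$ and in its dual. So the composite of \eqref{eq:span} with the action map is a surjection between spaces of equal dimension, and both maps are bijective.
\end{proof}

This proves Theorem~\ref{thm:alg}, which involves only $P$. Together with Proposition~\ref{prop:action}, it also proves Theorem~\ref{thm:main} for $\Gamma=O$ and the lift given by $O\subset G\rtimes O$.

\section{Equivalence of representations}\label{sec:equiv}

Now $\Gamma$ is arbitrary. Reductions to diagram automorphisms appear in the study of parahoric bundles \cite{DH,DHG}. We need one that respects the connections, and we need to know how it depends on the lift $\tilde Q$.

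\subsection{Gauge transformations}
Let $G_P=P\times_OG$, a simply connected semisimple group scheme over $C^\circ$. The bundles $P$ and $\tilde Q$ each induce a principal $(G\rtimes O)$-bundle. The isomorphisms from the first to the second that induce the identity of $P$ form a $G_P$-torsor $E$. A section $s$ of $E$ gives an isomorphism $\iota_s:\g_P\to\g_Q$. We use three known facts.
\begin{enumerate}[(i)]
\item On a smooth affine curve over an algebraically closed field of characteristic zero, every torsor under a simply connected semisimple group scheme is trivial \cite{Ha,He}.
\item The group of sections of $G_P$ over a punctured formal disc acts projectively, and algebraically, on each irreducible integrable module. This action integrates that of the Lie algebra \cite[Section 10]{HK}.
\item The ind-group $G_P(C^\circ)$ is connected \cite[Section 9]{HK}.
\end{enumerate}

\begin{prop}\label{prop:gauge}
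On the Hurwitz stack of $\tilde\Gamma$-covers there is an isomorphism of projective local systems
\[
I_{\tilde Q}:\HH(\Sigma,P;\bar W)\longrightarrow\HH(\Sigma,Q;W).
\]
At a general curve, it is induced by $\iota_s$ for any section $s$ of $E$ over $C^\circ$.
\end{prop}

\begin{proof}
First fix the curve, and choose $s$ by (i). All derivations of $\g$ are inner, so $\iota_s^*\nabla^Q=\nabla^P+\ad\beta$ for a $\g_P$-valued form $\beta$. Thus $\iota_s$ lifts to the central extensions at the $p_i$, with a correction term given by $\operatorname{Res}_{p_i}(\beta,\cdot)$. These terms have sum zero on $\g_P(C^\circ)$.

Near $p_i$, the map $\iota_s$ differs from the isomorphism that defines $\bar W_i$ by an element of the loop group. By (ii), there is an isomorphism $\bar W_i\to W_i$ over $\iota_s$, and it is unique up to a scalar. We obtain an isomorphism of coinvariants.

Changing $s$ modifies this isomorphism by the projective action of an element of $G_P(C^\circ)$ on $\HH(\Sigma,P;\bar W)$. Along any algebraic family of such elements, the logarithmic derivative of this action is given by $\g_P(C^\circ)$, which acts by zero. By (iii), the projective action is trivial. So, up to a scalar, the isomorphism does not depend on $s$.

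Now let the curve vary over a smooth irreducible base $B$, \'etale over the Hurwitz stack. Applying (i) to the geometric generic fibre gives a section $s$ over a finite \'etale cover of a dense open subset of $B$. Given a vector field on the base, lift it locally to a vector field $v$ on the family of punctured curves. The connection on blocks is induced by a first order operator $D^Q_v$ on $\bigotimes W_i$, the sum of a derivative along the base and of Sugawara operators \cite[Section 7]{HK}. For $X$ in the loop algebras it satisfies
\[
[D^Q_v,X]=\nabla^Q_vX\quad\text{modulo the centre}.
\]
The same holds for $P$. Under $\iota_s$ we have $\nabla^Q_v=\nabla^P_v+\ad\beta(v)$, where $\beta(v)$ is a section of $\g_P$ over the whole punctured curve. The loop algebras are perfect, so $D^Q_v-D^P_v-\beta(v)$ commutes with them. By Schur's lemma it is a scalar. Since $\beta(v)$ acts by zero on coinvariants, our isomorphism is projectively horizontal.

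Being independent of $s$, it descends to a dense open part of the Hurwitz stack. The fundamental group of this part surjects onto that of the stack, so the isomorphism of local systems extends.
\end{proof}

Fix a general curve $C$, and define an action of $A$ on $\HH(\Sigma,Q;W)$ by
\[
\pi_{\tilde Q}(a)=I_{\tilde Q}\,a\,I_{\tilde Q}^{-1}.
\]

\subsection{Change of lift}

\begin{lem}\label{lem:lift}
For $z\in H^1(\Sigma;Z_P)$, we have $\pi_{\tilde Q\ot z}(a)=\pi_{\tilde Q}(z\cdot a)$.
\end{lem}

\begin{proof}
Let $s$ and $s'$ be sections of the torsors attached to $\tilde Q$ and $\tilde Q\ot z$. Then $\iota_{s'}=\iota_s\circ\Ad h$, where $h$ is a multivalued section of $G_P$ over $C^\circ$. Continuation along a loop $\gamma$ multiplies $h$ by $z(\gamma)^{-1}$. So $I_{\tilde Q\ot z}=I_{\tilde Q}\,J$, where $J$ is the isomorphism between blocks for $P$ that is induced by $\Ad h$.

We extend $J$ to blocks with additional neutral points $x_j$, and choose for this a branch of $h$ near each $x_j$. The Taylor expansion of this branch lies in $G[[t]]$, which acts linearly on the module at $x_j$. The extended map has two properties.

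First, it is horizontal when the $x_j$ move and the branches are continued. Indeed, the connection in the direction of $x_j$ is given by the derivative and the operator $L_{-1}$ at $x_j$. The commutator of $L_{-1}$ with $\g[[t]]$ is $-\partial_t$, with no central term, and $h(x_j+t)$ is killed by $\partial_{x_j}-\partial_t$.

Second, it commutes with a coupon, provided that the same branch is used at all the points of its disc. Indeed, the sewing map is built from a genus zero block and the canonical element of a module and its contragredient. It therefore commutes with $\g[[t]]$, where $t$ is a coordinate on the disc, and hence with $G[[t]]$.

Now move $J$ through a closed graph $a$ with simple colours, choosing a branch along each edge and at each coupon. Where an edge meets a coupon, the two branches differ by an element of $Z$, which acts through the colour of the edge. The product of these factors is the pairing of $[a]$ with the monodromy $z^{-1}$ of $h$. Thus $aJ=\langle z,[a]\rangle^{-1}Ja$, that is, $JaJ^{-1}=z\cdot a$.
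\end{proof}

\subsection{Equivalence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\pi=\pi_{\tilde Q}$. The map $W\mapsto\bar W$ is a bijection. So, by Theorem~\ref{thm:iso}, $\pi$ identifies $A_{\chi(W)}$ with $\End\HH(\Sigma,Q;W)$, and each non-zero factor of $A$ arises exactly once.

Let $\phi\in\cm_W$. The corresponding loop of $\Gamma$-covers lifts to a path of $\tilde\Gamma$-covers from $\tilde Q$ to $\phi_*\tilde Q$. By Propositions~\ref{prop:gauge} and~\ref{prop:action}, and then by Lemma~\ref{lem:lift},
\[
\rho_\kz(\phi)\,\pi_{\tilde Q}(a)\,\rho_\kz(\phi)^{-1}=\pi_{\phi_*\tilde Q}(\phi(a))=\pi_{\tilde Q}(z_\phi\cdot\phi(a)).
\]
By \eqref{eq:star}, the last term is $\pi(\phi\star a)$. In particular $\phi$ preserves the kernel of $\pi$, and hence the factor $A_{\chi(W)}$. The element $\pi^{-1}(\rho_\kz(\phi))$ solves \eqref{eq:linear}, so it is proportional to $\rho_\alg(\phi)$.
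\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}, the representation in (a) is $A$, with the action \eqref{eq:star}. The ribbon category $\cc$, the action of $O$ and the characters of $Z$ are all defined over a cyclotomic field. This proves (a).

For (b), let $\gamma$ be a simple closed curve that is not isotopic to $\phi(\gamma)$. Choose an ideal triangulation of $\Sigma$. As in \eqref{eq:span}, $A$ is spanned by subspaces indexed by the colourings of the edges by $\Lambda_k$. Each is the image of a tensor product of spaces of invariants, one for each triangle. Cutting the double of $\Sigma$ along the doubled edges shows that the dimensions of these tensor products add up to $\dim A$. So $A$ is their direct sum.

Put $\gamma$ in normal position, and let $n_e$ be its intersection number with the edge $e$. The weight $\theta$ is fixed by $O$, so $\gamma$ can be coloured by $V_\theta$. The resulting element $a_\gamma$ involves only colourings $(\lambda_e)$ with $\lambda_e\leq n_e\theta$ in the dominance order.

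In each triangle, the component of $a_\gamma$ at the colouring $(n_e\theta)$ is the projection of a system of pairings to the Cartan components. At $q=1$ this is a product of non-zero functions on an irreducible variety, the product of three cones of highest weight vectors. It is therefore non-zero. For large $k$ it remains non-zero in $\cc$, because $q$ is close to $1$ and all the highest weights involved lie in $\Lambda_k$.

Thus, for large $k$, the line spanned by $a_\gamma$ determines the numbers $n_e$, and the same holds for $\phi(\gamma)$. These numbers determine the isotopy class of a curve. As $\phi\star a_\gamma$ is a non-zero multiple of $a_{\phi(\gamma)}$, it differs from $a_\gamma$. So $\phi$ acts non-trivially on some factor of $A$, and Theorem~\ref{thm:main} gives (b).
\end{proof}

\end{document}
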